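\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}

\title{Renormalized Arcs and Exact Counting\\ in the Circle and Divisor Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of computing exactly the number of lattice points under the hyperbola $mn=x$ and inside the circle $m^2+n^2=x$. We prove that both numbers can be computed deterministically in time $x^{3/10+o(1)}$. This goes below the exponent $1/3$ of the methods of Voronoi type, such as those of Tao, Croot and Helfgott and of Sladkey. The proof stops the continued fraction expansion of each direction at a renewal time. The corresponding arc is then described by a few renewal variables, and arcs with close variables can share one computation. We also compute $\sum_{n\le x}d_3(n)$, and the number of primes up to $x$ modulo $3$, in time $O(x^{1/2-\delta})$ for some $\delta>0$.
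\end{abstract}

\section{Introduction}

For $x\in\N=\{1,2,\ldots\}$ consider the counting functions
\[
D(x):=\sum_{n\le x}d(n)=\#\{(m,n)\in\N^2:\ mn\le x\},\qquad
C(x):=\#\{(m,n)\in\Z^2:\ m^2+n^2\le x\}.
\]
They are the subject of Dirichlet's divisor problem and of Gauss's circle problem. We are interested in the time needed to find their \emph{exact} values. For real $y\ge1$ we put $D(y):=D(\fl y)$.

Summing over columns, and using the symmetry in $m$ and $n$, takes time $x^{1/2+o(1)}$. A faster way goes back to Voronoi \cite{Vor}: one cuts the curve into about $x^{1/3}$ arcs, each close to a line of rational slope, and treats each arc by the Euclidean algorithm. For the disc this is also the order of the number of vertices of the convex hull of its lattice points, see Balog and B\'ar\'any \cite{BB}. An algorithm which traces that hull therefore cannot have an exponent below $1/3$. It is natural to ask whether any algorithm can. We show that the answer is yes.

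\begin{theorem}[Main Theorem]\label{main}
There is a deterministic algorithm which, given $x\in\N$, computes $D(x)$ and $C(x)$ exactly in time $x^{3/10+o(1)}$.
\end{theorem}

Thus the lattice points in a disc of radius $R$ centered at the origin can be counted in time $R^{3/5+o(1)}$, in place of $R^{2/3+o(1)}$. The best earlier bound known to us is the following one \cite{TCH,Sla}, whose method applies to $C(x)$ as well.

\begin{theorem}[Tao, Croot and Helfgott; Sladkey]\label{old}
$D(x)$ can be computed in time $x^{1/3+o(1)}$.
\end{theorem}

Our method resembles, and takes its terminology from, Cellarosi's work \cite{Cel} on the curves traced by the theta sums $\sum_{n<N}\exp(\pi in^2\alpha)$. There the continued fraction of $\alpha$ is followed up to the \emph{renewal time} at which its denominators first exceed $N$. Up to a small error, the rescaled curve is then a function of a few \emph{renewal variables}: the ratios to $N$ of two denominators, some neighboring digits, and a phase. The long initial part of the expansion is otherwise forgotten. A renewal theorem in the style of Sinai and Ulcigrai \cite{SU} turns this into a limit law. We carry out a reduction of the same kind for the arcs of a conic, and then apply the pigeonhole principle. There are many arcs and few essentially different values of the renewal variables, so most of the work can be shared.

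The same principle applies in dimension three. Let $D_3(x):=\#\{(m_1,m_2,m_3)\in\N^3:\ m_1m_2m_3\le x\}$. Here both the geometric method and the analytic method lead to the exponent $1/2$.

\begin{theorem}\label{three}
There are $\delta>0$ and a deterministic algorithm which computes $D_3(x)$ in time $O(x^{1/2-\delta})$.
\end{theorem}

The prime counting function $\pi(x)$ can be computed in time $x^{1/2+o(1)}$, see Lagarias and Odlyzko \cite{LO} and Hirsch, Kessler and Mendlovic \cite{HKM}. It was observed in \cite{TCH} that its parity can be found faster, by a reduction to $D$. Our theorems give the following.

\begin{cor}\label{primes}
(i) $\pi(x)$ modulo $2$ can be computed in time $x^{5/12+o(1)}$.

(ii) $\pi(x)$ modulo $3$ can be computed in time $O(x^{1/2-\delta})$ for some $\delta>0$.
\end{cor}

With Theorem \ref{old} in place of Theorem \ref{main}, the argument for (i) gives the exponent $3/7$. We do not know of an earlier exponent below $1/2$ for an odd modulus.

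\begin{remark}[Related methods]
The normal form of an arc which we use is essentially that of Iwaniec and Mozzochi \cite{IM}, who built on Bombieri and Iwaniec \cite{BI}; see also \cite{Hux}. In those works, coincidences between the parameters of different arcs are an obstacle to cancellation. For us they are the source of the saving. Tabulating small subproblems is an old device \cite{ADKF}. The closest precedents are Hiary's computation of $\zeta(\frac12+it)$ in time $t^{4/13+o(1)}$ from a table of short exponential sums \cite{Hia}, and Vishe's grouping of nearby horocycle segments \cite{Vis}. Those algorithms approximate smooth quantities. A lattice point count is a discontinuous function of the renewal variables, so every rounding error has to be located and repaired.
\end{remark}

\begin{remark}[Model and notation]
Time is measured on a random access machine with words of $O(\log x)$ bits. The memory used is bounded by the time. We call a task \emph{elementary} if it takes time $(\log x)^{O(1)}$. Arithmetic operations and square roots, to $O(\log x)$ bits of precision, are elementary. So is the evaluation of a \emph{linear floor sum} $\sum_{w=w_1}^{w_2}\fl{(aw+b)/c}$ with integer data of $O(\log x)$ bits, by the Euclidean algorithm.

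We write $\{\cdot\}$ for the fractional part and $\|\cdot\|$ for the distance to the nearest integer. Implied constants are absolute, and $x$ is always assumed large. We use freely that $n$ has $n^{o(1)}$ representations as $m_1m_2$, as $m_1m_2m_3$, and as $m_1^2+m_2^2$.
\end{remark}

\begin{remark}
The results are asymptotic, and we make no claim about practical running times. The value of $\delta$ given by our proof of Theorem \ref{three} is effective but very small.
\end{remark}

Here is the plan of the paper. In Section \ref{sec:ren} we dissect the quadrant by means of a renewal time, and derive an exact and an approximate renormalization formula for each piece. In Section \ref{sec:pat} we match the renormalized arcs with a small family of patterns. Section \ref{sec:main} proves the Main Theorem and Corollary \ref{primes}(i). Section \ref{sec:three} proves Theorem \ref{three} and Corollary \ref{primes}(ii).

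\section{Renormalization of Arcs}\label{sec:ren}

In this section we treat the two curves together. We set $\eps=+1$ for the circle and $\eps=-1$ for the hyperbola. For $z=(m,n)$ and $z'=(m',n')$ let
\[
\langle z,z'\rangle:=\begin{cases}mm'+nn'&\text{if }\eps=+1,\\ mn'+nm'&\text{if }\eps=-1,\end{cases}
\qquad G(z):=\langle z,z\rangle,\qquad
X:=\begin{cases}x&\text{if }\eps=+1,\\ 2x&\text{if }\eps=-1.\end{cases}
\]
In both cases
\begin{equation}\label{brahma}
\langle z,z'\rangle^2+\eps\det(z,z')^2=G(z)G(z').
\end{equation}
We have to compute
\[
\mathcal N:=\#\{z\in\N^2:\ G(z)\le X\},
\]
because $D(x)=\mathcal N$ when $\eps=-1$, and $C(x)=1+4\fl{\sqrt x}+4\mathcal N$ when $\eps=+1$.

Let $H$ be the least power of $2$ with $H^{20}\ge x$, and put $Z:=H^6$. Then $x\asymp H^{20}$ and $Z\asymp x^{3/10}$. For $V\ge2$ there are $O(V\log V)$ vectors $p\in\Z_{\ge0}^2$ with $0<G(p)\le V$. By partial summation,
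\begin{equation}\label{sumG}
\sum_{p\in\Z_{\ge0}^2,\ 0<G(p)\le V}G(p)^{-1/2}\ll V^{1/2}\log V .
\end{equation}

\subsection{The renewal time}

We expand all directions at once by the additive continued fraction algorithm. Start from the pair $((1,0),(0,1))$. As long as $G(p+p')\le Z$, replace the pair $(p,p')$ by the two pairs $(p,p+p')$ and $(p+p',p')$. For a given direction, the first step at which $G(p+p')>Z$ is its renewal time. The pairs at which the process stops are called \emph{terminal}.

\begin{lem}\label{dissect}
The open positive quadrant is a disjoint union of $O(Z\log Z)$ open rays through primitive vectors and $O(Z\log Z)$ open sectors
\[
\Sigma(p,r):=\{\xi p+sr:\ \xi,s>0\},
\]
where $p\in\Z_{\ge0}^2$, $r\in\N^2$, $\det(p,r)=\pm1$ and
\[
G(p)\le Z<G(r)\le4Z+2 .
\]
Each $p$ occurs in at most two sectors. The rays and sectors can be listed in time $Zx^{o(1)}$.
\end{lem}

\begin{proof}
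Every pair has determinant $1$. Each step divides the open cone spanned by a pair into two open cones and the ray through $p+p'$. The vectors created are therefore distinct and primitive, and they satisfy $0<G\le Z$. So there are $O(Z\log Z)$ steps.

Let $(p,p')$ be terminal and put $r=p+p'$. Its cone is the disjoint union of $\Sigma(p,r)$, $\Sigma(p',r)$ and the ray through $r$. By (\ref{brahma}) we have $\langle p,p'\rangle\le Z+1$, and hence $G(r)\le4Z+2$. Finally, a ray bounds at most two terminal cones.
\end{proof}

The ray through a primitive vector $p\in\N^2$ contributes $\lfloor\sqrt{X/G(p)}\rfloor$ to $\mathcal N$. It remains to treat the sectors. We call $\Sigma(p,r)$
\[
\text{\emph{axial} if }G(p)=0,\qquad\text{\emph{major} if }0<G(p)\le H^4,\qquad\text{\emph{minor} if }H^4<G(p)\le H^6 .
\]
Axial sectors occur only for the hyperbola, where there are two of them. They are postponed to Section \ref{sec:axial}.

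\subsection{An exact renormalization formula}

Fix a sector $\Sigma(p,r)$ which is not axial, and put
\[
N:=G(p),\qquad T:=\langle p,r\rangle,\qquad Y:=NX .
\]
By (\ref{brahma}) we have $T^2=NG(r)-\eps$. Consequently
\begin{equation}\label{T}
T^2\equiv-\eps\pmod N,\qquad T^2\ge NZ,\qquad T\ge\max(N,H^3).
\end{equation}
For $z=\xi p+sr$ let $w:=\langle p,z\rangle=\xi N+sT$. The map $z\mapsto(w,s)$ is a bijection from $\Z^2$ onto the set of integer pairs with $w\equiv Ts\pmod N$. By (\ref{T}), this congruence is equivalent to
\begin{equation}\label{cong}
s\equiv-\eps Tw\pmod N .
\end{equation}
In these coordinates the sector is given by $0<s<w/T$, and (\ref{brahma}) becomes
\begin{equation}\label{norm}
NG(z)=w^2+\eps s^2 .
\end{equation}

The curve $G=X$ meets the two sides of the sector at $w=\sqrt Y$ and at $w=w_*:=\sqrt Y(1+\eps T^{-2})^{-1/2}$. A \emph{row} of the sector is an integer $w$ strictly between these two numbers. For $w$ between them define
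\[
\sigma(w):=\sqrt{\eps(Y-w^2)},\qquad \varphi(w):=\frac{Tw+\eps\sigma(w)}{N}.
\]
Every row satisfies $0<\sigma(w)<w/T$. The computation of a single value $\fl{\varphi(w)}=\fl{(Tw+\fl{\eps\sigma(w)})/N}$ is elementary.

\begin{prop}[Exact Renormalization Formula]\label{exact}
The contribution of $\Sigma(p,r)$ to $\mathcal N$ equals
\begin{equation}\label{rowsum}
\sum_{\text{rows }w}\fl{\varphi(w)}
\end{equation}
plus a quantity whose computation is elementary.
\end{prop}

\begin{proof}
For an integer $w\ge1$, the number of $s$ satisfying (\ref{cong}) and $0<s<w/T$ is
\[
\nu(w)=\fl{\frac{(w-1)/T+\eps Tw}{N}}-\fl{\frac{\eps Tw}{N}} .
\]
Let $\eps=+1$. If $w\le w_*$, all these $s$ satisfy $w^2+s^2\le Y$. If $w\ge\sqrt Y$, none does. On a row the condition is $0<s\le\sigma(w)$. So the contribution is
\[
\sum_{1\le w\le w_*}\nu(w)+\sum_{\text{rows}}\Big(\fl{\varphi(w)}-\fl{Tw/N}\Big).
\]
Let $\eps=-1$. If $w\le\sqrt Y$, all these $s$ satisfy $w^2-s^2\le Y$. If $w\ge w_*$, none does. On a row we must discard the $s$ with $0<s<\sigma(w)$, and there are $-\fl{\varphi(w)}-1-\fl{-Tw/N}$ of them. So the contribution is
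\[
\sum_{1\le w<w_*}\nu(w)+\sum_{\text{rows}}\Big(\fl{\varphi(w)}+1+\fl{-Tw/N}\Big).
\]
In both cases everything except (\ref{rowsum}) is a combination of a bounded number of linear floor sums.
\end{proof}

\subsection{An approximate renormalization formula}

We number the rows starting from the end $w=\sqrt Y$. Put
\[
\kappa:=\{\eps\sqrt Y\},\qquad w_0:=\eps\fl{\eps\sqrt Y},\qquad c:=\frac{(4Y)^{1/4}}{N},\qquad w=w_0-\eps j .
\]
Then $\eps(\sqrt Y-w)=j+\kappa$, and the rows correspond to consecutive integers $j\ge0$. We write $\varphi_j:=\varphi(w_0-\eps j)$.

\begin{lem}[Approximate Renormalization Formula]\label{approx}
In a sector which is not axial, every row satisfies
\begin{equation}\label{sizes}
j\ll H^4N^{-1/2},\qquad \sigma(w)\ll H^7 .
\end{equation}
In a minor sector, moreover,
\begin{equation}\label{arf}
\varphi_j=\frac{Tw_0}{N}-\eps\frac TN\,j+\eps c\sqrt{j+\kappa}+O(H^{-1}).
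\end{equation}
\end{lem}

\begin{proof}
Put $y=j+\kappa$. By (\ref{T}),
\[
y\le|w_*-\sqrt Y|\ll\frac{\sqrt Y}{T^2}\ll\frac{H^4}{\sqrt N},\qquad
\sigma(w)<\frac wT\ll\sqrt{X/Z}\ll H^7 .
\]
We have $\sigma(w)^2=y(2\sqrt Y-\eps y)$ and $y/\sqrt Y\ll T^{-2}$. Therefore
\[
\Big|\frac{\sigma(w)}N-c\sqrt y\Big|\ll\frac{\sigma(w)}{NT^2}\ll\frac{H}{N^2},
\]
which is at most $H^{-1}$ in a minor sector.
\end{proof}

The renewal variables of a minor arc are the four numbers $\{Tw_0/N\}$, $\{T/N\}$, $c$ and $\kappa$. Apart from a known integer-valued linear function, they determine $\varphi_j$ up to $O(H^{-1})$.

\subsection{Estimates for rows close to lattice points}

An error of size $H^{-1}$ can change $\fl{\varphi_j}$ only when $\varphi_j$ is close to an integer. We cannot say how often this happens in a given sector. The total over all sectors, however, is controlled by the number of representations of the integers near $X$.

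\begin{lem}\label{near}
Fix $A>0$. The total number of rows with $j\ge1$ and $\|\varphi_j\|\le A/H$, in all minor sectors together, is at most $H^6x^{o(1)}$.
\end{lem}

\begin{proof}
Implied constants in this proof may depend on $A$. Let $w$ be such a row and write $\sigma=\sigma(w)$. Let $n$ be the integer nearest to $\varphi(w)$, and put $s=\eps(Nn-Tw)$. Then $s$ satisfies (\ref{cong}), and $|s-\sigma|\le AN/H$. So $(w,s)$ corresponds to a point $z\in\Z^2$. By (\ref{norm}) and (\ref{sizes}),
\begin{equation}\label{close}
|G(z)-X|=\frac{|s^2-\sigma^2|}{N}\ll\frac\sigma H+\frac N{H^2}\ll H^6 .
\end{equation}

We claim that $z$ lies in the sector, except for at most one row of each sector. Since $j\ge1$, we have $\sigma\ge Y^{1/4}\gg N^{1/4}H^5$. On the other hand $N/H\le N^{1/4}H^{7/2}$. Hence $s>0$.

The function $w/T-\sigma(w)$ vanishes at $w_*$. Between $w_*$ and $\sqrt Y$ we have $|\sigma'(w)|=w/\sigma(w)>T$. Therefore, by (\ref{T}),
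\[
\frac wT-\sigma(w)\ge\Big(T-\frac1T\Big)|w-w_*|\ge\frac N2\,|w-w_*| .
\]
If $s\ge w/T$, the left side is at most $AN/H$, and so $|w-w_*|\le2A/H<1/2$. This proves the claim.

The sectors are disjoint, and a point of a sector determines its coordinate $w$. The remaining rows thus give distinct points $z\in\N^2$ satisfying (\ref{close}). There are $O(H^6)$ possible values of $G(z)$, each taken $x^{o(1)}$ times. The exceptional rows number $O(Z\log Z)$.
\end{proof}

\section{Approximation by Patterns}\label{sec:pat}

In this section we round the renewal variables. We first explain how an exact sum is recovered from rounded data, and then we count the possible outcomes of the rounding.

\subsection{Blocks and patterns}

A \emph{block} is a sequence of real numbers $(\varphi_j)_{j\in I}$, indexed by an interval of integers, such that computing any one $\fl{\varphi_j}$ is elementary. A \emph{pattern} is a sequence of rationals $(\rho_j)_{j\in I}$. It is specified by a label of $O(\log x)$ bits, from which computing any one $\rho_j$ is elementary. Its \emph{length} is $|I|$.

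Let $0<\eta<1/4$ be rational. The block is \emph{$\eta$-matched} with the pattern if we are given $\alpha\in\Q$ and a polynomial $n(j)$ of degree at most $2$, with integer coefficients, such that
\begin{equation}\label{match}
|\varphi_j-n(j)-\alpha-\rho_j|\le\eta\qquad(j\in I).
\end{equation}
All these data are assumed to have $O(\log x)$ bits.

\begin{lem}\label{query}
A pattern can be prepared in time $|I|\,x^{o(1)}$ so that, for every block $\eta$-matched with it, the sum $\sum_{j\in I}\fl{\varphi_j}$ can be computed exactly in time
\[
\big(1+\#\{j\in I:\ \|\varphi_j\|\le2\eta\}\big)\,x^{o(1)} .
\]
\end{lem}

\begin{proof}
Store $\sum_j\fl{\rho_j}$, together with the indices $j$ sorted by the value of $\{\rho_j\}$. We have
\[
\sum_{j\in I}\fl{n(j)+\alpha+\rho_j}=\sum_{j\in I}n(j)+|I|\fl\alpha+\sum_{j\in I}\fl{\rho_j}+\#\{j\in I:\ \{\rho_j\}\ge1-\{\alpha\}\},
\]
and the last term is found by binary search. If $\|\alpha+\rho_j\|>\eta$, then (\ref{match}) gives $\fl{\varphi_j}=\fl{n(j)+\alpha+\rho_j}$. The other indices form at most two runs in the sorted list, which are also found by binary search. For each of them we compute $\fl{\varphi_j}$ and correct the sum. By (\ref{match}), all of them satisfy $\|\varphi_j\|\le2\eta$.
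\end{proof}

Note that the constant term $\alpha$ is not part of the pattern.

\subsection{Minor sectors}

A minor sector with $N$ much smaller than $Z$ has more than $H$ rows, and we shall cut it into several blocks. The blocks are aligned with $j=0$, which keeps the number of patterns small.

\begin{prop}\label{minor}
The rows of all minor sectors can be partitioned into $O(H^6\log^2H)$ single rows and blocks, with the following properties. Each block consists of rows with $j\ge1$ and is $O(H^{-1})$-matched with a pattern. The distinct patterns which occur have total length $O(H^6\log^3H)$. The partition and the matchings can be computed in time $H^6x^{o(1)}$.
\end{prop}

\begin{proof}
\emph{The blocks.} Fix a minor sector, and let $\Lambda$ be the power of $2$ with $\Lambda\le H^3N^{-1/2}<2\Lambda$. Then $1\le\Lambda\le H$. Let $J$ be the last row index. By (\ref{sizes}) and the definition of $c$,
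\begin{equation}\label{Jc}
J\ll\Lambda H,\qquad c\ll H^5N^{-3/4}\ll H^{1/2}\Lambda^{3/2}.
\end{equation}
The rows with $j<\Lambda$ are kept as single rows. For every power of two $W$ with $\Lambda\le W\le J$, cut $[W,2W)$ into $\Lambda$ intervals of length $W/\Lambda$. Discard those lying beyond $J$. Truncate the one containing $J$ at $J$, and split it into $O(\log H)$ dyadic intervals, that is, intervals of the form $[i2^e,(i+1)2^e)$ with $i,e\in\Z_{\ge0}$.

In this way we get $O(\Lambda\log H)$ dyadic intervals $I$. Each lies in some $[W,2W)$, and
\begin{equation}\label{IW}
|I|\le W/\Lambda\ll H,\qquad W\ll\Lambda H\le H^2 .
\end{equation}
By Lemma \ref{dissect} and (\ref{sumG}), the sum of $\Lambda$ over all minor sectors is $O(H^6\log H)$. This bounds the number of single rows and blocks.

\emph{The rounding.} Fix $I\subset[W,2W)$, with first element $j_0$. Write
\[
c\sqrt{j+\kappa}=f_{\gamma,\kappa}(j),\qquad\text{where}\quad f_{\gamma,\kappa}(t):=\gamma\sqrt{(t+\kappa)/W},\quad\gamma:=c\sqrt W .
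\]
By (\ref{Jc}) and (\ref{IW}) we have $\gamma\ll H\Lambda^2$. Choose
\[
\tilde\gamma\in\frac{\Lambda^2}{H}\,\Z_{\ge0},\quad|\gamma-\tilde\gamma|\le\frac{2\Lambda^2}{H},
\qquad\qquad
\tilde\kappa\in\frac W{H^2}\,\Z\cap[0,1],\quad|\kappa-\tilde\kappa|\le\frac{2W}{H^2},
\]
and put $E=f_{\gamma,\kappa}-f_{\tilde\gamma,\tilde\kappa}$. Since $f_{\gamma,\kappa}''(t)=-\frac14\gamma W^{-1/2}(t+\kappa)^{-3/2}$, on $[W,2W]$ we have
\[
|E''|\ll\frac{|\gamma-\tilde\gamma|}{W^2}+\frac{\gamma|\kappa-\tilde\kappa|}{W^3}\ll\frac{\Lambda^2}{HW^2}.
\]
As $|I|\le W/\Lambda$, Taylor's formula gives $E(j)=E(j_0)+E'(j_0)(j-j_0)+O(H^{-1})$ on $I$. Inserting this in (\ref{arf}), we obtain
\[
\varphi_j=\alpha_0+\beta(j-j_0)+\eps f_{\tilde\gamma,\tilde\kappa}(j)+O(H^{-1})\qquad(j\in I),
\]
where $\alpha_0=T(w_0-\eps j_0)/N+\eps E(j_0)$ and $\beta=-\eps T/N+\eps E'(j_0)$.

Choose $b\in\Z$ and $\tilde\beta\in H^{-2}\Z\cap[0,1)$ with $|\beta-b-\tilde\beta|\le2H^{-2}$, and a rational $\alpha$ within $H^{-1}$ of $\alpha_0$. Let $\rho_j$ be an approximation within $H^{-1}$ of
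\[
\tilde\beta(j-j_0)+\eps f_{\tilde\gamma,\tilde\kappa}(j),
\]
computed by a fixed rule from the label $(\Lambda,W,I,\tilde\gamma,\tilde\kappa,\tilde\beta)$. Since $|I|\ll H$, the inequality (\ref{match}) holds with $n(j)=b(j-j_0)$ and $\eta=O(H^{-1})$. These choices only require $\gamma,\kappa,\alpha_0,\beta$ to $O(\log x)$ bits, so making them is elementary.

\emph{The patterns.} Fix $\Lambda$ and $W$. There are $O(H^2)$ values of $\tilde\gamma$, at most $1+H^2/W$ values of $\tilde\kappa$, and $H^2$ values of $\tilde\beta$. The dyadic subintervals of $[W,2W)$ have total length $O(W\log H)$. By (\ref{IW}), the patterns with these $\Lambda$ and $W$ have total length
\[
\ll H^2\Big(1+\frac{H^2}W\Big)H^2\,W\log H=H^4(W+H^2)\log H\ll H^6\log H .
\]
There are $O(\log^2H)$ pairs $(\Lambda,W)$.
\end{proof}

\subsection{Axial sectors}\label{sec:axial}

Near the asymptotes of the hyperbola, quadratic patterns take the place of square roots.

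\begin{prop}\label{axial}
The contribution of an axial sector to $\mathcal N$ can be computed in time $H^6x^{o(1)}$.
\end{prop}

\begin{proof}
By symmetry we may assume $p=(0,1)$. Then $r=(1,k)$ with $2k>Z$, and the sector is given by $m>0$, $n>km$. Its contribution is
\[
\sum_{1\le m\le\sqrt{x/k}}\big(\fl{x/m}-km\big),\qquad\text{where }\sqrt{x/k}\ll H^7 .
\]
We add the terms with $m\le H^6$ one by one. We cut the remaining range into $O(H^6)$ blocks of length $H$ and fewer than $H$ further terms, which are also added one by one.

On a block starting at $m_0>H^6$ we have, for $0\le j<H$,
\[
\Big|\frac x{m_0+j}-\frac x{m_0}+\frac{x}{m_0^2}\,j-\frac x{m_0^3}\,j^2\Big|\le\frac{xH^3}{m_0^4}\le\frac1H .
\]
Reduce the coefficients of $j$ and $j^2$ modulo $1$, and round them down to multiples of $H^{-2}$ and $H^{-3}$ respectively. The block is then $3H^{-1}$-matched with one of $H^5$ patterns $\rho_j=\tilde\beta j+\tilde\gamma j^2$, each of length $H$.

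If $m\ll H^7$ and $\|x/m\|\le6/H$, then $m$ divides an integer within $O(H^6)$ of $x$. There are $H^6x^{o(1)}$ such $m$. Lemma \ref{query} concludes the proof.
\end{proof}

\section{Computation of the Counting Functions}\label{sec:main}

We can now assemble the algorithm.

\begin{proof}[Proof of Theorem \ref{main}]
List the rays and sectors by Lemma \ref{dissect}. The contribution of each ray is elementary, and the axial sectors are covered by Proposition \ref{axial}. By Proposition \ref{exact}, it remains to compute the sums (\ref{rowsum}).

In the major sectors we add the terms one by one. By (\ref{sizes}) and (\ref{sumG}), their total number is
\[
\ll\sum_{0<G(p)\le H^4}H^4G(p)^{-1/2}\ll H^6\log H .
\]

In the minor sectors we use Proposition \ref{minor}. Single rows are evaluated directly. A pattern is prepared as in Lemma \ref{query} when its label first appears, and is kept in a balanced search tree. This takes total time $H^6x^{o(1)}$. Each block is then evaluated by Lemma \ref{query}. There are $H^6x^{o(1)}$ blocks, and by Lemma \ref{near} the total number of corrections is also $H^6x^{o(1)}$.

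Thus $\mathcal N$ is computed in time $H^6x^{o(1)}=x^{3/10+o(1)}$.
\end{proof}

\begin{remark}
The exponent comes from a balance. If a typical arc is to have $H$ rows, the number of arcs is about $(\sqrt x/H)^{2/3}$. The patterns have total length about $H^6$. The two quantities agree for $H=x^{1/20}$, while the choice $H=1$ corresponds to Theorem \ref{old}.
\end{remark}

\begin{proof}[Proof of Corollary \ref{primes}(i)]
Let $\omega(n)$ be the number of distinct prime factors of $n$. As in \cite{TCH}, we use
\[
\sum_{a\le\sqrt x}\mu(a)D(x/a^2)=\sum_{n\le x}2^{\omega(n)}\equiv1+2\sum_{k\ge1}\pi(x^{1/k})\pmod4 .
\]
The algorithm of Lagarias, Miller and Odlyzko \cite{LMO} computes $\pi(y)$ in time $y^{2/3+o(1)}$. So the terms with $k\ge2$ cost $x^{1/3+o(1)}$, and it suffices to compute the left side.

Let $A=\fl{x^{7/24}}$. By Theorem \ref{main}, the terms with $a\le A$ cost $x^{3/10+o(1)}A^{2/5}=x^{5/12+o(1)}$. With $M(y):=\sum_{a\le y}\mu(a)$, the other terms add up to
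\[
\sum_{n\le x/A^2}d(n)\big(M(\sqrt{x/n})-M(A)\big).
\]
Tabulate $d$, $\mu$ and $M$ up to $x/A^2\asymp x^{5/12}$ by sieving. This provides $M(\sqrt{x/n})$ for $n\ge x^{1/6}$.

The values $n<x^{1/6}$ are treated in decreasing order, as in \cite{Paw}. For $y=\sqrt{x/n}$ we have $M(y)=1-\sum_{2\le k\le y}M(y/k)$, and every $M(y/k)=M(\sqrt{x/(nk^2)})$ is already known. Grouping the $k$ with the same value of $\fl{y/k}$ leaves $O(\sqrt y)$ terms. Their total number is $\ll\sum_{n<x^{1/6}}(x/n)^{1/4}\ll x^{3/8}$.
\end{proof}

\section{The Divisor Problem with Three Factors}\label{sec:three}

In this section lattice reduction plays the role of the continued fraction algorithm. We cover the surface $m_1m_2m_3=x$ by thin boxes, as in Elkies's method for finding points near curves \cite{Elk}. In a reduced basis, most boxes fit into a small cube, and there are few possible configurations inside such a cube.

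\subsection{Three algorithms in fixed dimension}

We use the following results. In each of them the dimension $d$ is fixed, and the algorithm is deterministic and runs in polynomial time.
\begin{itemize}
\item[(B)] (Barvinok \cite{Bar}.) One can count the integer points of a bounded polyhedron in $\mathbb R^d$ given by rational inequalities.
\item[(L)] (Lenstra, Lenstra and Lov\'asz \cite{LLL}.) Let $Q$ be a rational positive definite quadratic form on $\Z^d$, with Gram determinant $\Delta^2$. One can find a basis $v^{(1)},\ldots,v^{(d)}$ of $\Z^d$ with $\prod_iQ(v^{(i)})^{1/2}\le2^{d(d-1)/4}\Delta$.
\item[(F)] (Frank and Tardos \cite{FT}.) Given $a\in\Q^d$ and $S\in\N$, one can find $\tilde a\in\Z^d$ with $|\tilde a|_\infty\le2^{4d^3}S^{d(d+2)}$ such that $a\cdot b$ and $\tilde a\cdot b$ have the same sign for all $b\in\Z^d$ with $|b|_1<S$.
\end{itemize}
By repeatedly bisecting the coordinate ranges, (B) also lists the integer points of a polyhedron, at an elementary cost for each point.

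\subsection{Cells and slivers}

Let $0<\delta_0\le1/100$ be a constant to be chosen later. Let $u$ and $L$ be powers of $2$ with
\[
u\asymp x^{\delta_0},\qquad L\asymp x^{1/4}/u .
\]
Implied constants will not depend on $\delta_0$. By inclusion and exclusion, the number of triples counted by $D_3(x)$ which have a coordinate smaller than $L$ is
\[
3\sum_{m<L}D(x/m)-3\sum_{m,n<L}\fl{\frac x{mn}}+(L-1)^3 .
\]
By Theorem \ref{main}, this is computed in time $(x^{3/10}L^{7/10}+L^2)x^{o(1)}=L^2x^{o(1)}$.

The other triples lie in $O(\log^3x)$ boxes $\prod_{i=1}^3[M_i,2M_i)$, where the $M_i\ge L$ are powers of $2$. The count in such a box is trivial unless $x/8<M_1M_2M_3\le x$. We fix a box satisfying this condition, and by symmetry we assume $M_1\le M_2\le M_3$.

For $R$ a power of $2$, cut the base $[M_1,2M_1)\times[M_2,2M_2)$ into $R^2$ equal half-open rectangles, called \emph{$R$-cells}. Let $g(t_1,t_2)=x/(t_1t_2)$, and let $\ell$ be the affine function tangent to $g$ at the lower left corner of a given cell. The function $g$ is convex, and $|\partial_i\partial_jg|\ll M_3/(M_iM_j)$ on the base. So on the cell
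\begin{equation}\label{tangent}
0\le g-\ell\le C_1M_3R^{-2},
\end{equation}
where $C_1$ is an absolute integer constant.

The points of the box which lie over the cell and satisfy $m_3\le\ell(m_1,m_2)$ are counted by (B). What remains is the \emph{sliver} of the cell: the set of integer points of the box which lie over the cell and satisfy
\[
\ell(m_1,m_2)<m_3,\qquad m_1m_2m_3\le x .
\]

Consider an $L$-cell. Put $a_i(t):=-\partial_ig(t)\asymp M_3/M_i$, and write $a_i$ for its value at the corner of the cell. Define
\[
Q(v):=\Big(\frac{M_1}L\Big)^2(v_1-a_1v_3)^2+\Big(\frac{M_2}L\Big)^2(v_2-a_2v_3)^2+\Big(\frac{M_3}{L^2}\Big)^2v_3^2 .
\]
For this form $\Delta=M_1M_2M_3L^{-4}\asymp u^4$. Let $m^0$ be the point of the graph of $g$ over the corner. By (\ref{tangent}), every point $m$ of the sliver satisfies
\begin{equation}\label{width}
|v\cdot(m-m^0)|\ll Q(v)^{1/2}\qquad(v\in\Z^3).
\end{equation}
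Compute a basis $v^{(1)},v^{(2)},v^{(3)}$ by (L). We call the cell \emph{good} if $Q(v^{(i)})\ge1$ for all $i$, and \emph{bad} otherwise.

\begin{lem}\label{good}
The points in the slivers of all good $L$-cells can be counted in time $(L^2+u^{C_2})x^{o(1)}$, where $C_2$ is an absolute constant.
\end{lem}

\begin{proof}
In a good cell, (L) gives $Q(v^{(i)})^{1/2}\ll u^4$ for each $i$. The substitution $y_i=v^{(i)}\cdot m-\fl{v^{(i)}\cdot m^0}$ is an affine bijection of $\Z^3$. By (\ref{width}), it maps the sliver into the cube $[-B,B]^3$, where $B\ll u^4$ is an integer which does not depend on the cell.

The sliver is defined by eight inequalities: four for the cell, two for $M_3\le m_3<2M_3$, and the two displayed in its definition. On integer points each can be written as $P(y)\ge0$, where $P$ has degree at most $3$ and integer coefficients of $O(\log x)$ bits.

Apply (F) to the $20$ coefficients of $P$, with $S=20B^3+1$. We get a polynomial with integer coefficients of size $u^{O(1)}$, which has the same sign as $P$ at every integer point of the cube. The number of points of the sliver is therefore determined by eight such polynomials. There are $u^{O(1)}$ possibilities for them. When a possibility first appears, we test all points of the cube and store the result.
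\end{proof}

\begin{lem}\label{bad}
The number of bad $L$-cells is $O(L^2u^{-4})$.
\end{lem}

\begin{proof}
A bad cell has a vector $v\ne0$ with $Q(v)<1$. Since $M_1,M_2\ge L$, we have $v_3\ne0$. With $h=|v_3|$ we get
\[
1\le h<L^2/M_3,\qquad\|ha_i\|<L/M_i\quad(i=1,2).
\]
On the cell, $a_i(t)$ varies by $O(M_3/(M_iL))$, so $ha_i(t)$ varies by $O(L/M_i)$. Hence every point $t$ of the cell satisfies
\begin{equation}\label{resonant}
\|ha_i(t)\|\ll L/M_i\qquad(i=1,2).
\end{equation}

Fix $h$. The map $t\mapsto(a_1(t),a_2(t))=(x/(t_1^2t_2),\,x/(t_1t_2^2))$ is injective on the base. Its Jacobian is $3x^2/(t_1t_2)^4\asymp M_3^2/(M_1M_2)^2$. The coordinate $a_i$ ranges over an interval of length $O(M_3/M_i)$, and $hM_3/M_i\ge1$. So the values of $a_i$ allowed by (\ref{resonant}) have measure $O(M_3L/M_i^2)$. It follows that the points $t$ satisfying (\ref{resonant}) have area $O(L^2)$.

Summing over $h$, the bad cells have total area $O(L^4/M_3)$. Each cell has area $M_1M_2/L^2$, so their number is $O(L^6/x)=O(L^2u^{-4})$.
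\end{proof}

\subsection{Proof of Theorem \ref{three} and of Corollary \ref{primes}(ii)}

\begin{proof}[Proof of Theorem \ref{three}]
The good $L$-cells are handled by (B) and Lemma \ref{good}. Put $R=Lu^2$, and cut each bad $L$-cell into $u^4$ $R$-cells. By Lemma \ref{bad} this produces $O(L^2)$ cells.

For each of them, count the points below its own tangent plane by (B). Then list all integer points over the cell with $\ell<m_3\le\ell+C_1M_3R^{-2}$, and test which ones belong to its sliver. By (\ref{tangent}) no point of the sliver is missed, and every listed point satisfies
\[
|m_1m_2m_3-x|\ll xR^{-2}\ll L^2 .
\]
Different cells give different points. So at most $L^2x^{o(1)}$ points are listed altogether.

Summing over the boxes, the total time is $(L^2+u^{C_2})x^{o(1)}$. Choose $\delta_0=\min(1/100,\,1/(4C_2))$. The time is then $x^{1/2-2\delta_0+o(1)}$, and the theorem holds with $\delta=\delta_0$.
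\end{proof}

\begin{proof}[Proof of Corollary \ref{primes}(ii)]
Let $f$ be the multiplicative function with Dirichlet series $\zeta(s)^3/\zeta(3s)$. Since
\[
\frac{1-z^3}{(1-z)^3}=1+\sum_{k\ge1}3k\,z^k,
\]
we have $f(p^k)=3k$ for every prime power. In particular, $9$ divides $f(n)$ whenever $\omega(n)\ge2$. Hence
\[
\sum_{a\le x^{1/3}}\mu(a)D_3\big(\fl{x/a^3}\big)=\sum_{n\le x}f(n)\equiv1+3\sum_{k\ge1}k\,\pi(x^{1/k})\pmod9 .
\]
By Theorem \ref{three}, with $\delta\le1/100$, the left side is computed in time
\[
\ll x^{1/3+o(1)}+\sum_{a\ge1}(x/a^3)^{1/2-\delta}\ll x^{1/2-\delta}.
\]
The terms with $k\ge2$ on the right cost $x^{1/3+o(1)}$ by \cite{LMO}. This determines $\pi(x)$ modulo $3$.
\end{proof}

\end{document}
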